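\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Negatively pinched K\"ahler--Einstein manifolds]{Negatively pinched K\"ahler--Einstein manifolds without bounded holomorphic functions}
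\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension we construct a complete simply connected K\"ahler--Einstein manifold, with pinched negative sectional curvature, on which every bounded holomorphic function is constant. In particular, the conjecture that complete simply connected negatively curved K\"ahler manifolds are bounded domains fails for Einstein metrics. We also show that every complete simply connected K\"ahler manifold with pinched negative sectional curvature is biholomorphic to a totally geodesic holomorphic retract of a K\"ahler--Einstein manifold with the same properties.
\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler manifold $(M,g)$ has \emph{pinched negative sectional curvature} if its Riemannian sectional curvature $K(g)$ lies between two negative constants. It is \emph{K\"ahler--Einstein} if $\Ric(g)$ is a constant multiple of $g$. The basic example with both properties is the unit ball $\Bb_d\subset\Cb^d$.

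Suppose that $M$ is complete and simply connected, with pinched negative sectional curvature. Then $M$ resembles the ball in many ways. It is a contractible Stein manifold~\cite{GW79}, and D.~Wu and S.T.~Yau~\cite{WY20} proved that its Kobayashi, Bergman and K\"ahler--Einstein metrics exist and are bi-Lipschitz to $g$. For convex domains, F.~Bracci, H.~Gaussier and A.~Zimmer~\cite{BGZ} showed that negative pinching, even of the bisectional curvature, excludes analytic discs from the boundary and forces a smooth boundary to have finite type.

A classical conjecture asserted that $M$ is biholomorphic to a bounded domain, or at least carries a non-constant bounded holomorphic function; see~\cite{GW79}, \cite[p.~322]{MS80} and~\cite{Yau82}. Two counterexamples have recently appeared.

\begin{theorem}[OpenAI~\cite{OAI1,OAI2}]\label{thm:known} \
\begin{enumerate}
\item There is a contractible domain in $\Cb^3$ which has a complete K\"ahler metric of pinched negative sectional curvature, but no bounded holomorphic map to $\Cb^3$ with nowhere vanishing Jacobian.
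\item In some large dimension there is a contractible domain which has a complete K\"ahler metric with $K\leq -1$, but no non-constant bounded holomorphic function. The curvature of this metric is unbounded below.
\end{enumerate}
\end{theorem}

These statements do not settle the Einstein case. That case was singled out by H.~Guenancia and U.~Hamenst\"adt~\cite{GH25}, who constructed compact negatively curved K\"ahler--Einstein manifolds not covered by the ball. It is much more rigid. A complex manifold has, up to scale, at most one complete K\"ahler--Einstein metric of negative Ricci curvature, so the metric can no longer be adapted to the example. Moreover, an Einstein metric of negative sectional curvature automatically has bounded curvature.

Our main result is that both forms of the conjecture fail in the Einstein case.

\begin{theorem}\label{thm:main}
There exist $d_0$ and $C>1$ such that, for every $d\geq d_0$, there is a complete K\"ahler--Einstein manifold $(M,g)$ of complex dimension $d$ with the following properties:
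\begin{enumerate}
\item $M$ is diffeomorphic to $\mathbb R^{2d}$,
\item $-C\leq K(g)\leq -1$, and
\item every bounded holomorphic function on $M$ is constant.
\end{enumerate}
\end{theorem}

\begin{rem} \
\begin{enumerate}
\item The Carath\'eodory metric of $M$ vanishes identically, while the other three classical invariant metrics are complete and bi-Lipschitz to each other.
\item The constant $C$ does not depend on $d$. We do not compute $d_0$.
\end{enumerate}
\end{rem}

The manifold $M$ is assembled from copies of one domain in $\Cb^d$, which is already a counterexample to the stronger form of the conjecture.

\begin{theorem}\label{thm:domain}
For every $d\geq d_0$ there is a contractible domain $\Omega\subset\Cb^d$ which has a complete K\"ahler--Einstein metric of pinched negative sectional curvature, but no bounded holomorphic immersion into any complex Euclidean space.
\end{theorem}

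Both results rest on a general procedure which makes a negatively curved K\"ahler metric Einstein by adding dimensions.

\begin{theorem}\label{thm:retract}
Suppose that $(Z,g)$ is a complete simply connected K\"ahler manifold with pinched negative sectional curvature. Then for every sufficiently large $d$ there is a complete simply connected K\"ahler--Einstein manifold $Y$ of dimension $d$, with pinched negative sectional curvature, which contains $Z$ as a totally geodesic complex submanifold and retracts holomorphically onto it. The metric induced on $Z$ is bi-Lipschitz to $g$.
\end{theorem}

The manifold $Y$ is a ball bundle over $Z$, and we start from the ansatz of E.~Calabi~\cite{Cal79}. The curvature of such bundles has been studied by J.~Bland~\cite{Bla86} and in~\cite{GH25} for Th\"ullen domains, and in~\cite{HCW25,HCWZ26} for more general disc bundles. In Theorem~\ref{thm:retract} the base satisfies no equation, so the Einstein condition does not reduce to an ordinary differential equation.

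Our method says nothing about low dimensions or about compact quotients.

\begin{question}
Does Theorem~\ref{thm:main} hold for $d=2$? Does the universal cover of a compact K\"ahler--Einstein manifold of negative sectional curvature always carry a non-constant bounded holomorphic function?
\end{question}

Section~\ref{sec:outline} states the three results on which the proofs depend, and Section~\ref{sec:prel} collects some elementary facts. The first of the three results is proved in Sections~\ref{sec:weight}--\ref{sec:threefold}, the second in Section~\ref{sec:approx}, and the third in Section~\ref{sec:perturb}. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorems~\ref{thm:domain} and~\ref{thm:retract} in Section~\ref{sec:last}. Theorem~\ref{thm:known} is not used.

\section{Outline of the proof of Theorem~\ref{thm:main}}\label{sec:outline}

We write $\ddb\phi$ for the Hermitian form $(\phi_{i\bar j})$. The curvature tensor of a K\"ahler metric $g=\ddb\phi$ is
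\begin{equation}\label{eq:curv}
R_{i\bar jk\bar l}=-\phi_{i\bar jk\bar l}+g^{p\bar q}\phi_{ik\bar q}\phi_{p\bar j\bar l},
\end{equation}
and $\Ric(g)=-\ddb\log\det g$. For a Hermitian form $h$, put $(h\odot h)_{i\bar jk\bar l}=h_{i\bar j}h_{k\bar l}+h_{i\bar l}h_{k\bar j}$. Our model of the ball is the Siegel domain
\[
\Uc_n=\{(w,z)\in\Cb\times\Cb^{n-1}:\delta_n>0\},\qquad \delta_n=\Real w-\abs{z}^2,
\]
with the metric $b=\ddb(-\log\delta_n)$. It satisfies $R(b)=-b\odot b$. We drop the index of $\delta_n$ when it is clear.

A tensor $\xi=(\xi^{i\bar j})$ is \emph{planar} if $\xi=p\otimes\bar p-r\otimes\bar r$ for some $(1,0)$-vectors $p,r$. We write $R(\xi)=R_{i\bar jk\bar l}\xi^{i\bar j}\xi^{k\bar l}$. These numbers encode the sectional curvature, see Section~\ref{sec:prel}.

\begin{definition}
A K\"ahler metric $g$ has \emph{bounded geometry} if it is complete and $\nabla^jR$ is bounded for every $j\geq0$. It is \emph{admissible} if in addition
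\begin{equation}\label{eq:adm}
(R+g\odot g)(\xi)\leq\tfrac14\abs{\xi}^2\qquad\text{for all planar }\xi.
\end{equation}
\end{definition}

Here and below, tensors carry the Hilbert--Schmidt norm.

The first step is to modify $\Uc_3$ near one boundary point, so that bounded holomorphic functions lose a derivative along a hypersurface.

\begin{theorem}\label{thm:threefold}
There exist $W\geq1$, a smooth function $\varphi_0$ on $\Uc_2$, and an admissible metric $g=\ddb\phi$ on
\[
Z=\{(w,z,s)\in\Uc_2\times\Cb:e^{\varphi_0(w,z)}\abs{s}^2<1\}
\]
such that:
\begin{enumerate}
\item where $\abs{w}>W$, we have $\varphi_0=-\log\delta_2$ (so that $Z$ coincides with $\Uc_3$ there) and $\phi=-\log\delta_3$;
\item every bounded holomorphic function $F$ on $Z\cap\{\abs{w}<1/2\}$ satisfies $\partial F/\partial s=0$ along $\{s=0\}$.
\end{enumerate}
\end{theorem}

The second step solves the Einstein equation on a ball bundle, to any prescribed order in the reciprocal of the dimension. If $\Theta$ is a nowhere vanishing holomorphic $n$-form, then $\det_\Theta g$ denotes the determinant of $g$ in a frame on which $\Theta$ equals $1$.

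\begin{theorem}\label{thm:approx}
Suppose that $g=\ddb\phi$ is an admissible metric on a complex $n$-manifold $Z$, that $\Theta$ is as above, and that $k\geq1$ is an integer. For $d=n+m$, put
\[
\varphi=\frac{(d+1)\phi-\log\det_\Theta g}{m},\qquad Y=\{(z,s)\in Z\times\Cb^m:e^{\varphi(z)}\abs{s}^2<1\}.
\]
If $d$ is large enough, then $Y$ carries a K\"ahler metric $G$ of bounded geometry and a function $E$, bounded with all its covariant derivatives, such that:
\begin{enumerate}
\item $\Ric(G)+(d+1)G=-\ddb E$ and $\abs{E}\leq d^{-k}$;
\item $\abs{\nabla^jR(G)}+\abs{\nabla^jE}\leq d^5$ for $0\leq j\leq5$;
\item $-C\abs{\xi}^2\leq R(G)(\xi)\leq-\frac23\abs{\xi}^2$ for all planar $\xi$, with $C$ independent of $d$;
\item over any open subset of $Z$ on which $\log\det_\Theta g=(n+1)\phi$, we have $\varphi=\phi$, $E=0$ and $G=\ddb\big(\phi-\log(1-e^\phi\abs{s}^2)\big)$;
\item $\frac12g\leq G|_{Z\times\{0\}}\leq 2g$.
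\end{enumerate}
\end{theorem}

The third step removes the error. Since the error only becomes small as the dimension grows, we need a priori estimates whose constants are polynomial in the dimension.

\begin{theorem}\label{thm:perturb}
There are absolute constants $k$ and $d_1$ with the following property. Suppose that $(X,G)$ is a K\"ahler manifold of bounded geometry and dimension $d\geq d_1$, that $E$ is bounded with all its covariant derivatives, and that (1) and (2) of Theorem~\ref{thm:approx} hold. Then $X$ has a complete K\"ahler metric $G'$ with
\[
\Ric(G')=-(d+1)G'\qquad\text{and}\qquad\abs{G'-G}_G+\abs{R(G')-R(G)}_G\leq1/d.
\]
\end{theorem}

Together, Theorems~\ref{thm:threefold} and~\ref{thm:approx} give an almost Einstein modification of the ball inside an arbitrarily small boundary cap. The derivative which is lost in the cap is, by analytic continuation, also lost at the centre of the ball. We make this modification in infinitely many disjoint caps, and then apply Theorem~\ref{thm:perturb}.

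\section{Preliminaries}\label{sec:prel}

Identify real tangent vectors with their $(1,0)$-parts. The planar tensors are exactly those of the form $\xi=\frac i2(X\otimes\bar Y-Y\otimes\bar X)$; take $X=p+r$ and $Y=i(p-r)$. If $X,Y$ are orthonormal as real vectors, then
\begin{equation}\label{eq:sec}
K(X,Y)=2R(\xi)\qquad\text{and}\qquad\tfrac12\leq\abs{\xi}^2\leq1.
\end{equation}
A planar tensor has at most one positive and one negative eigenvalue. Since $(g\odot g)(\xi)=(\tr_g\xi)^2+\abs{\xi}^2$, it follows that
\begin{equation}\label{eq:odot}
\abs{\xi}^2\leq(g\odot g)(\xi)\leq2\abs{\xi}^2.
\end{equation}
In particular, if $g$ has bounded geometry and pinched negative sectional curvature, then $\mu g$ is admissible for all small $\mu>0$.

The dilations $D_r(w,z)=(r^2w,rz)$ and the Heisenberg translations
\[
(w,z)\mapsto\big(w+2\ip{z,z_0}+\abs{z_0}^2+it,\ z+z_0\big),\qquad t\in\mathbb R,
\]
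are isometries of $(\Uc_n,b)$, and the translations preserve $\delta$. Given $p=(w_0,z_0)\in\Uc_n$, a composition of these maps which sends $(1,0)$ to $p$ is
\begin{equation}\label{eq:iota}
\iota_p(w,z)=\big(w_0+\delta(p)(w-1)+2\delta(p)^{1/2}\ip{z,z_0},\ z_0+\delta(p)^{1/2}z\big).
\end{equation}
Covariant derivatives at $p$ can be estimated by pulling back with $\iota_p$ and taking ordinary derivatives at $(1,0)$. As $\delta(p)$ and $\abs{z_0}^2$ are at most $\abs{w_0}$, this gives
\begin{equation}\label{eq:logw}
\abs{\nabla^j\log\abs{w}}\leq C_j(\delta/\abs{w})^{1/2},\qquad\abs{\nabla^j\log\delta}\leq C_j\qquad(j\geq1).
\end{equation}

The next lemma lets us change the scale of $b$ near a boundary point.

\begin{lemma}\label{lem:interp}
Given $c,W,\varepsilon>0$, there is a smooth function $\rho$ on $\Uc_n$ such that:
\begin{enumerate}
\item $\rho+c\log\delta$ is constant on $\{\abs{w}\leq W\}$, and $\rho=-\log\delta$ when $\abs{w}$ is large;
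\item $\ddb\rho$ is bounded with all its covariant derivatives;
\item for each $p\in\Uc_n$ there is a number $a$ between $c$ and $1$ such that $\abs{\nabla^j(\ddb\rho-ab)}\leq\varepsilon$ at $p$, for $j=0,1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell=\log\abs{w}$ and $t=\log(\abs{w}/\delta)\geq0$. Choose a smooth monotone function $a$ on $\mathbb R$ which equals $c$ on $(-\infty,\log W]$ and $1$ near $+\infty$. Let $a_1$ be the primitive of $a$ which is the identity near $+\infty$. Then $\rho=a(\ell)t-a_1(\ell)$ satisfies (1). As $\ell$ is pluriharmonic,
\[
\ddb\rho=ab+a'(\partial\ell\otimes\bar\partial t+\partial t\otimes\bar\partial\ell)+(a''t-a')\,\partial\ell\otimes\bar\partial\ell.
\]
By~\eqref{eq:logw}, the derivatives of $t$ are bounded and those of $\ell$ are $O(e^{-t/2})$. Since $te^{-t}$ is bounded, (2) follows. So does (3), if we choose $a$ with its first four derivatives small enough.
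\end{proof}

\section{A weight without holomorphic sections}\label{sec:weight}

Hartogs domains with irregular weights are a classical source of counterexamples about bounded holomorphic functions; see N.~Sibony~\cite{Sib75}. We need a weight whose Levi form is comparable to $b$. It will be a lacunary sum, built from arrays of peak functions in the manner of the Ryll--Wojtaszczyk polynomials~\cite{RW83}.

\begin{proposition}\label{prop:weight}
There is a smooth function $\varphi_0$ on $\Uc_2$ such that:
\begin{enumerate}
\item $\ddb\varphi_0$ is bi-Lipschitz to $b$ and bounded with all its covariant derivatives;
\item $\varphi_0=-\log\delta$ when $\abs{w}$ is large;
\item if $F$ is holomorphic on $\Uc_2\cap\{\abs{w}<1/2\}$ and $\abs{F}^2e^{-\varphi_0}$ is bounded, then $F=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\gamma\in\Cb$ let $P_\gamma(w,z)=\exp(-w+2z\bar\gamma-\abs{\gamma}^2)$, so that
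\[
\abs{P_\gamma}=e^{-\delta-\abs{z-\gamma}^2}.
\]
Composition with a Heisenberg translation turns $P_\gamma$ into a unimodular multiple of $P_{\gamma-z_0}$. For $0<a<1$ define
\[
\Psi(\zeta)=\log\frac{\abs{1-2\zeta}^2+a}{1+a},\qquad\kappa=\sum_{\gamma\in\mathbb Z+i\mathbb Z}\Psi(P_\gamma).
\]
The function $\Psi$ is smooth and subharmonic, and $\Psi(0)=0$. So $\kappa$ is smooth and plurisubharmonic on $\Cb^2$. We have $\Psi(\zeta)\leq8\abs{\zeta}$ for $\abs{\zeta}\leq1$, $\abs{\Psi(\zeta)}\leq8\abs{\zeta}$ for $\abs{\zeta}\leq1/e$, and $\Psi(1/2)\leq\log a$. Hence there is a constant $C_0$, \emph{independent of $a$}, such that on $\Uc_2$
\begin{equation}\label{eq:kappa}
\begin{aligned}
\kappa&\leq C_0&&\text{everywhere},\\
\abs{\kappa}&\leq C_0e^{-\delta}&&\text{where }\delta\geq1,\\
\kappa&\leq C_0+\log a&&\text{where some }P_\gamma\text{ in the sum equals }1/2.
\end{aligned}
\end{equation}

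For fixed $a$, the Heisenberg translates of $\kappa$ are uniformly bounded in every $C^l$ norm on compact subsets of $\Cb^2$. With constants depending on $a$, we also have on $\Uc_2$
\begin{equation}\label{eq:dkappa}
\abs{\kappa}\leq Ce^{-\delta/2},\qquad\abs{\nabla^l\kappa}\leq C_l\min\{\delta^{1/2},e^{-\delta/2}\}\quad(l\geq1).
\end{equation}
For $\delta\leq1$ this follows from~\eqref{eq:iota}. For $\delta\geq1$ it follows from the Cauchy estimates on a $b$-ball of small fixed radius, on which $\sum_\gamma\sup\abs{P_\gamma}\leq C\delta e^{-3\delta/4}$.

Let $\eta,\epsilon>0$ and $q\geq2$. These parameters and $a$ will be chosen below. Lemma~\ref{lem:interp}, with $c=\epsilon$ and $W=1$, gives a function $\rho$ with $\ddb\rho$ bi-Lipschitz to $b$. Let $\chi\geq0$ be a smooth function of $\abs{w}$ which equals $1$ for $\abs{w}\leq1/2$ and $0$ for $\abs{w}\geq1$. Put
\[
\kappa_j=\kappa\circ D_{q^j},\qquad\Sigma=\sum_{j\geq j_0}\kappa_j,\qquad\varphi_0=\rho+\eta\chi\Sigma.
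\]
Then (2) holds. By~\eqref{eq:dkappa}, $\nabla^l\Sigma$ is bounded for every $l\geq1$, and
\[
\delta^{1/2}\big(\abs{\Sigma}+\abs{\nabla\Sigma}\big)\leq C\sum_{j\geq j_0}\delta^{1/2}e^{-q^{2j}\delta/2}\leq Cq^{-j_0}.
\]
By~\eqref{eq:logw}, $\abs{\nabla^l\chi}\leq C_l\delta^{1/2}$ for $l\geq1$. Hence $\ddb(\chi\Sigma)$ is bounded with all its derivatives, and $\ddb(\chi\Sigma)\geq-Cq^{-j_0}b$. So (1) holds if $j_0$, which is chosen last, is large enough.

\medskip
\noindent\textbf{Claim.} The parameters can be chosen so that the following holds for some $\vartheta<1$. Suppose that $j\geq j_0$, that $\delta(p)=q^{-2j}$, and that $\iota_p$ maps $\Uc_2\cap\{\abs{w}\leq10\}$ into $\{\abs{w}<1/2\}$. Let $S=\{\delta=q^{-2},\ \abs{w}\leq10\}$. Then every holomorphic function $F$ on $\Uc_2\cap\{\abs{w}<1/2\}$ satisfies
\[
\abs{F(p)}^2e^{-\varphi_0(p)}\leq\vartheta\max_{\iota_p(S)}\abs{F}^2e^{-\varphi_0}.
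\]

\noindent\emph{Proof of Claim.} We pull everything back by $\iota_p$, so that $p=(1,0)$. Then $\kappa_{j+i}$ is a Heisenberg translate of $\kappa$ composed with $D_{q^i}$. In particular, one of the summands of $\kappa_j$ is $\Psi(e^{it}P_\gamma)$ with $\abs{\gamma}^2\leq1/2$ and $\abs{t}\leq\pi$. On the complex line
\[
\mathcal L=\{w=2z\bar\gamma-\abs{\gamma}^2+\log2+it\}
\]
we have $e^{it}P_\gamma=1/2$ and $\delta=\log2-\abs{z-\gamma}^2$. So $\mathcal L\cap\{\delta\geq q^{-2}\}$ is a closed disc in $\{\abs{w}\leq7\}$ with boundary in $S$. Let $p'$ be its centre.

The points $p$ and $p'$ lie in a fixed compact subset of the convex domain $V=\{\delta>1/4,\ \abs{w}<10\}$. By the Schwarz--Pick lemma there is an absolute constant $\vartheta_0<1$ such that, for $f$ holomorphic on $V$,
\begin{equation}\label{eq:pick}
\sup_V\abs{f}\leq1\ \text{ and }\ \abs{f(p')}\leq\tfrac12\quad\Longrightarrow\quad\abs{f(p)}^2\leq\vartheta_0.
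\end{equation}

Put $C_1=3C_0+2$. Choose $\eta$ so that $\vartheta:=\vartheta_0e^{\eta C_1}<1$, and let $a=4^{-1/\eta}$. On $S\cup\{p\}$, the oscillation of $\sum_{j_0\leq i<j}\kappa_i$ is at most $C(a)\sum_{i\geq1}q^{-i}$. Choose $q$ so that this is at most $1$, and let $\epsilon=\eta/(2\log q)$. Then $\rho-\rho(p)=\eta$ on $S$. By~\eqref{eq:kappa}, we have $\sum_{i\geq j}\abs{\kappa_i(p)}\leq C_0$, and $\sum_{i>j}\abs{\kappa_i}\leq C_0$ on $S$. Using~\eqref{eq:kappa} once more for $\kappa_j$, we obtain
\[
\varphi_0-\varphi_0(p)\leq\eta C_1\ \text{ on }S,\qquad\varphi_0-\varphi_0(p)\leq\eta C_1-\log4\ \text{ on }S\cap\mathcal L.
\]

Take any $B>\max_S\abs{F}^2e^{-\varphi_0}$, and let $f=(Be^{\varphi_0(p)+\eta C_1})^{-1/2}F$. Every point of $V$ lies on a disc in a line $\{w=\text{const}\}$ with boundary in $S$. So the maximum principle gives $\abs{f}\leq1$ on $V$. Applied on $\mathcal L$, it gives $\abs{f(p')}\leq1/2$. The Claim now follows from~\eqref{eq:pick}.

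\medskip
To prove (3), let $j$ be large, and take any $p_j$ with $\delta(p_j)=q^{-2j}$ and $\abs{w(p_j)}<1/4$. The Claim produces points $p_{j+1},p_{j+2},\dots$ with $\delta(p_i)=q^{-2i}$, along which $\abs{F}^2e^{-\varphi_0}$ is multiplied by at least $1/\vartheta$ at each step. Indeed, by~\eqref{eq:iota} the step from $p_i$ takes place in a set of Euclidean diameter $O(q^{-i})$, so all the steps stay in $\{\abs{w}<1/2\}$. Since $\abs{F}^2e^{-\varphi_0}$ is bounded, $F(p_j)=0$. Thus $F$ vanishes on an open piece of a real hypersurface, and so $F=0$.
\end{proof}

\section{The curvature of ball bundles}\label{sec:bundles}

In this section $g=\ddb\phi$ and $L=\ddb\varphi$ are K\"ahler metrics on a complex manifold $Z$. Put
\[
u=e^{\varphi(z)}\abs{s}^2,\qquad Y=\{(z,s)\in Z\times\Cb^m:u<1\},
\]
\[
G=\ddb\big(\phi-\log(1-u)\big).
\]
We also write $v=1-u$, $y=1/v$ and $x=y-1$.

Fix a point $(z_0,s_0)\in Y$. Locally we may replace $s$ by $e^{f(z)}s$ and $\varphi$ by $\varphi-2\Real f$, with $f$ holomorphic, without changing $u$. So we may assume that $\varphi$ and its pure holomorphic derivatives vanish at $z_0$, up to any given order. After subtracting a pluriharmonic function, the same holds for $\phi$. We always make this normalization.

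Let $G^V=\ddb(-\log(1-\abs{s}^2))$ and $\theta=\partial(-\log(1-\abs{s}^2))$. At our point, $\abs{\theta}^2_{G^V}=u$. Treating the values of $x$ and $y$ at this point as constants, put
\[
g_x=g+xL,\qquad\Lambda=yL,\qquad h=\Lambda\oplus G^V.
\]
Latin indices refer to $Z$ and Greek indices to $\Cb^m$.

\begin{lemma}\label{lem:curv}
At $(z_0,s_0)$ we have $G=g_x\oplus G^V$ and $R(G)=-h\odot h+T$. Up to the symmetries of a K\"ahler curvature tensor, the only non-zero components of $T$ are
\begin{align*}
T_{i\bar jk\bar l}&=\big(R(g_x)+yL\odot L\big)_{i\bar jk\bar l},\\
T_{i\bar jk\bar\nu}&=-y\,\bar\theta_\nu\nabla^{g_x}_kL_{i\bar j},\\
T_{i\bar j\mu\bar\nu}&=-\theta_\mu\bar\theta_\nu\big(\Lambda-\Lambda g_x^{-1}\Lambda\big)_{i\bar j}.
\end{align*}
In particular, if $L=g$ and $g$ satisfies~\eqref{eq:adm}, then $R(G)(\xi)\leq-\frac34\abs{\xi}^2$ for all planar $\xi$.
\end{lemma}

\begin{proof}
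Use normal coordinates for $g_x$ at $z_0$. With $X(s)=\abs{s}^2/(1-\abs{s}^2)$, the potential of $G$ is
\[
\Phi=\phi-\log(1-\abs{s}^2)+X\varphi+\tfrac12X(1+X)\varphi^2+O(\varphi^3).
\]
At the point, $X=x$, $X_\mu=y\theta_\mu$ and $X_{\mu\bar\nu}=y(G^V_{\mu\bar\nu}+\theta_\mu\bar\theta_\nu)$. The formula for $G$ follows. Apart from the purely vertical ones, the non-zero derivatives of $\Phi$ of types $(2,1)$ and $(2,2)$ are, up to symmetry,
\begin{gather*}
\Phi_{i\mu\bar j}=X_\mu L_{i\bar j},\qquad\Phi_{i\bar jk\bar\nu}=X_{\bar\nu}\varphi_{i\bar jk},\qquad\Phi_{i\bar j\mu\bar\nu}=X_{\mu\bar\nu}L_{i\bar j},\\
\Phi_{i\bar jk\bar l}=\big(-R(g_x)+xyL\odot L\big)_{i\bar jk\bar l}.
\end{gather*}
Substituting in~\eqref{eq:curv}, and using $y^2-xy=y$, we obtain the formula for $R(G)$.

If $L=g$, then $g_x=\Lambda=yg$ and $h=G$. The horizontal block $\alpha$ of a planar tensor $\xi$ is planar. So
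\[
T(\xi)=y\big(R(g)+g\odot g\big)(\alpha)\leq\tfrac14y\abs{\alpha}_g^2\leq\tfrac14\abs{\xi}_G^2,
\]
and we conclude with~\eqref{eq:odot}.
\end{proof}

The following coordinates give estimates which are uniform as $u\to1$.

\begin{lemma}\label{lem:chart}
Fix $j\geq0$, a point $p=(z_0,s_0)\in Y$, and holomorphic coordinates $\zeta$ on $Z$ centred at $z_0$. Then there are holomorphic coordinates on $Y$ centred at $p$ in which $G(p)=(vg+uL)\oplus I_m$ and the following holds. The derivatives of order at most $j$, at $p$, of $\zeta$, of $u$ and of the coefficients of $G$ are universal polynomials in $\sqrt{u(p)}$, $\sqrt{v(p)}$ and the derivatives of order at most $j$ of the coefficients of $g$ and $L$ at $z_0$.

Consequently, if $g$ has bounded geometry, and $L$ is bi-Lipschitz to $g$ and bounded with all its covariant derivatives, then $G$ has bounded geometry.
\end{lemma}

\begin{proof}
Normalize $\phi$ and $\varphi$ to order $j+2$. Their remaining derivatives at $z_0$, up to this order, are derivatives of $g$ and $L$. Let $u_0=u(p)$ and $v_0=v(p)$, and rotate $\Cb^m$ so that $s_0=(\sqrt{u_0},0,\dots,0)$. Define coordinates $(\hat\zeta,\hat s_1,\hat s')$ by
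\begin{equation}\label{eq:chart}
\zeta=\sqrt{v_0}\,\hat\zeta,\qquad s=s_0+(v_0\hat s_1,\sqrt{v_0}\,\hat s').
\end{equation}
Then
\[
\frac{v}{v_0}=1-2\sqrt{u_0}\Real\hat s_1-v_0\abs{\hat s_1}^2-\abs{\hat s'}^2-\frac{e^{\varphi(\sqrt{v_0}\hat\zeta)}-1}{v_0}\abs{s}^2.
\]
Since $\varphi$ vanishes to second order, no negative power of $v_0$ occurs in the Taylor coefficients of this function. Its value at $p$ is $1$, and $\phi-\log(v/v_0)$ is a potential for $G$. This proves the first assertion.

A K\"ahler manifold of bounded geometry has, at each point, holomorphic coordinates in which the metric is uniformly comparable to the Euclidean one and has uniformly bounded derivatives of every order~\cite[Theorem 9]{WY20}. Taking these for $\zeta$, we see that each $\nabla^jR(G)$ is bounded. Finally, $G$ dominates the pullback of $g$, and $\abs{\partial\log v}_G\leq1$. So $G$ is complete.
\end{proof}

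\section{Proof of Theorem~\ref{thm:threefold}}\label{sec:threefold}

We apply Section~\ref{sec:bundles} with base $\Uc_2$ and $m=1$. Using a unit vertical vector, write a planar tensor in block form as
\[
\xi=\begin{pmatrix}\alpha&\beta\\ \beta^*&\tau\end{pmatrix},
\]
where $\alpha$ is a horizontal tensor, $\beta$ is a horizontal vector and $\tau\in\mathbb R$. Put $\Gamma=u(\Lambda-\Lambda g_x^{-1}\Lambda)$ and
\[
I(\xi)=(h\odot h)(\xi)+2\tau\,\Gamma_{i\bar j}\alpha^{i\bar j}+2\Gamma(\beta,\beta).
\]
Then Lemma~\ref{lem:curv} says that
\begin{equation}\label{eq:split}
-R(G)(\xi)=I(\xi)-\big(R(g_x)+yL\odot L\big)(\alpha)-4\Real\big(T_{i\bar jk\bar\nu}\alpha^{i\bar j}\beta^k\big).
\end{equation}

\begin{lemma}\label{lem:alg}
If $0<\sigma\leq1$ and $\Gamma\leq(1-\sigma)\Lambda$, then $I(\xi)\geq\sigma\abs{\xi}_h^2+4\Gamma(\beta,\beta)$ for all planar $\xi$.
\end{lemma}

\begin{proof}
By continuity, and after a change of sign, we may assume that $\tau>0$. Let $p=(\beta/\sqrt\tau,\sqrt\tau)$. The Schur complement $\xi-p\otimes\bar p$ is horizontal, with no positive eigenvalue and at most one negative eigenvalue. So $\xi=p\otimes\bar p-r\otimes\bar r$ with $r$ horizontal. Then
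\[
\abs{\xi}_h^2=(\tr_h\xi)^2+2\big(\abs{p}_h^2\abs{r}_h^2-\abs{\ip{p,r}_h}^2\big)\geq2\tau\Lambda(r,r).
\]
Therefore
\[
I(\xi)=(\tr_h\xi)^2+\abs{\xi}_h^2+4\Gamma(\beta,\beta)-2\tau\Gamma(r,r)\geq\sigma\abs{\xi}_h^2+4\Gamma(\beta,\beta).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:neg}
Suppose that $L$ is bi-Lipschitz to $b$ and that its first two covariant derivatives are bounded. If $\lambda$ is large enough, then there are $c,\varepsilon>0$ such that $R(G)(\xi)\leq-c\abs{\xi}_G^2$ for all planar $\xi$ over any point $z_0\in\Uc_2$ for which either
\begin{enumerate}
\item $g=\lambda b$ near $z_0$, or
\item $L=b$ near $z_0$, and for some $a\in[1,\lambda]$ we have $\abs{\nabla^j(g-ab)}\leq\varepsilon$ at $z_0$, for $j=0,1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unmarked norms are taken with respect to $b$. The positive constants $c_1$ and $C$ may change from line to line, but are independent of $\lambda$ and of the point.

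(1) In normal coordinates for $b$, the derivatives of $g_x=\lambda b+xL$ of order at most two differ from those of $\lambda b$ by $O(x)$, and $g_x^{-1}=O(1/(\lambda+x))$. Hence
\[
R(g_x)=-\lambda\,b\odot b+O(x),\qquad\abs{\nabla^{g_x}L}\leq C.
\]
For large $\lambda$ we have $g\geq L$, so $g_x\geq\Lambda$. The eigenvalues $e_1\leq e_2\leq1$ of $\Lambda$ with respect to $g_x$ are both comparable to $y/(\lambda+y)$. Put $\sigma=1-u(1-e_1)$, so that $\sigma\geq e_1$. The eigenvalues of $\Gamma$ with respect to $\Lambda$ are $u(1-e_i)$. So
\[
\Gamma\geq0\qquad\text{and}\qquad(1-C\sigma)\Lambda\leq\Gamma\leq(1-\sigma)\Lambda.
\]
In particular $\sigma\Lambda+\Gamma\geq c_1\Lambda$. Now~\eqref{eq:split} and Lemma~\ref{lem:alg} give
\begin{align*}
-R(G)(\xi)&\geq\sigma\tau^2+c_1y\abs{\beta}^2+(c_1\sigma y^2+\lambda-Cy)\abs{\alpha}^2-Cy\abs{\alpha}\abs{\beta}\\
&\geq\sigma\tau^2+c_1y\abs{\beta}^2+\Big(\frac{c_1y^3}{\lambda+y}+\lambda-Cy\Big)\abs{\alpha}^2.
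\end{align*}
If $\lambda$ is large, then $c_1y^3/(\lambda+y)+\lambda\geq2Cy$ for all $y\geq1$. Indeed, the second term suffices when $y\leq\lambda/(2C)$, and the first suffices otherwise. Fix such a $\lambda$. Since $y/(\lambda+y)\geq1/(\lambda+1)$, the quantity $-R(G)(\xi)$ is at least a positive constant times $\tau^2+y\abs{\beta}^2+y^2\abs{\alpha}^2$. This is comparable to $\abs{\xi}_G^2$.

(2) Suppose first that $g=ab$. Then $L$ is parallel, $R(g_x)+yL\odot L=-(a-1)b\odot b$, and $0\leq\Gamma\leq(1-1/\lambda)\Lambda$. So
\[
-R(G)(\xi)\geq\lambda^{-1}\abs{\xi}_h^2\geq\lambda^{-3}\abs{\xi}_G^2.
\]
By Lemma~\ref{lem:chart}, a change of size $\varepsilon$ in the $2$-jet of $g$ changes $G$ and $R(G)$ by $O(\varepsilon)$ in the coordinates~\eqref{eq:chart}, uniformly in $u$. It remains to take $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefold}]
Let $\varphi_0$ be given by Proposition~\ref{prop:weight}, with $\varphi_0=-\log\delta_2$ for $\abs{w}>W_1\geq1$. If $F$ is as in (2), then the Cauchy estimate on the fibres gives
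\[
\abs{\partial_sF(w,z,0)}^2\leq\norm{F}^2_\infty e^{\varphi_0(w,z)}.
\]
So (2) follows from Proposition~\ref{prop:weight}.

Let $\lambda$ and $\varepsilon$ be given by Lemma~\ref{lem:neg} for $L=\ddb\varphi_0$; we may assume that $\varepsilon<1/2$. Apply Lemma~\ref{lem:interp} on $\Uc_2$, with parameters $(\lambda,W_1+1,\varepsilon)$, to obtain $\rho$. Put
\[
\Phi=\rho-\log(1-e^{\varphi_0}\abs{s}^2).
\]
By Lemmas~\ref{lem:chart} and~\ref{lem:neg}, the metric $\ddb\Phi$ on $Z$ has bounded geometry and pinched negative sectional curvature. Also, there is $W_2>W_1$ such that $\Phi=-\log\delta_3$ for $\abs{w}>W_2$.

Choose $\mu\in(0,1)$ so that $\mu\ddb\Phi$ is admissible. Apply Lemma~\ref{lem:interp} on $\Uc_3$, with parameters $(\mu,W_2+1,\varepsilon')$, to obtain $\rho'$. The function $\rho'-\mu\Phi$ is equal to a constant $c_0$ where $W_2<\abs{w}<W_2+1$. Define $\phi=\mu\Phi+c_0$ where $\abs{w}<W_2+1$, and $\phi=\rho'$ where $\abs{w}>W_2$. For the metrics $ab$ with $a\in[\mu,1]$, the left side of~\eqref{eq:adm} is non-positive. So if $\varepsilon'$ is small, then $\ddb\phi$ satisfies~\eqref{eq:adm} everywhere. It is bi-Lipschitz to $\ddb\Phi$, hence complete, and it has bounded geometry. Finally, (1) holds for $W$ large.
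\end{proof}

\section{Almost Einstein metrics: Proof of Theorem~\ref{thm:approx}}\label{sec:approx}

We correct the metric of Section~\ref{sec:bundles} order by order, as in adiabatic limit constructions (see for instance~\cite{Fin04}). The small parameter is $1/m$. Note that
\[
L=\ddb\varphi=g+\frac1mA,\qquad\text{where }A=(n+1)g+\Ric(g).
\]
The tensor $A$ is bounded with all its derivatives. So $L$ is a K\"ahler metric for large $m$.

Let $\mathcal A$ be the ring of polynomials in $u$ whose coefficients are real functions on $Z$, bounded with all their covariant derivatives. We look for a metric of the form
\[
G=\ddb\Phi,\qquad\Phi=\phi-\log v+\psi(z,u),\qquad\psi=\sum_{i=2}^{k+1}m^{-i}\psi_i,
\]
where the $\psi_i\in\mathcal A$ do not depend on $m$.

\subsection{The formal solution}
At a normalized point with $s=(\sqrt u,0,\dots,0)$ we have $\partial u=\sqrt u\,ds_1$ and $\ddb u=uL\oplus I_m$. So, at the centre of the coordinates~\eqref{eq:chart}, $G$ is the direct sum of $(1+v\psi_u)I_{m-1}$ and
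\begin{equation}\label{eq:matrix}
\begin{pmatrix}
g+\frac umA+v(\partial_z\bar\partial_z\psi+u\psi_uL)&u^{1/2}v^{3/2}\,\partial_z\psi_u\\[3pt]
u^{1/2}v^{3/2}\,\bar\partial_z\psi_u&1+v^2(\psi_u+u\psi_{uu})
\end{pmatrix}.
\end{equation}
For large $m$, then, $G$ is positive and bi-Lipschitz to $\ddb(\phi-\log v)$. In particular it is complete. Setting $u=0$ gives (5).

Let $\mathcal D$ be the determinant of~\eqref{eq:matrix}, divided by $\det g$. It is a polynomial in $1/m$ with coefficients in $\mathcal A$ and constant term $1$. Undoing the changes of coordinates, we find that the determinant of $G$ with respect to $\Theta\wedge ds_1\wedge\dots\wedge ds_m$ is
\[
e^{m\varphi}\,({\det}_\Theta g)\,v^{-(d+1)}(1+v\psi_u)^{m-1}\,\mathcal D.
\]
By the definition of $\varphi$, this equals $e^{(d+1)\Phi+E}$, where
\[
E=(m-1)\log(1+v\psi_u)+\log\mathcal D-(m+n+1)\psi.
\]
Hence $\Ric(G)+(d+1)G=-\ddb E$.

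Expand $E$ in powers of $1/m$. There is no constant term, and for $1\leq i\leq k$ the coefficient of $m^{-i}$ is
\[
v\,\partial_u\psi_{i+1}-\psi_{i+1}+Q_i,
\]
where $Q_i\in\mathcal A$ depends only on $g$ and $\psi_2,\dots,\psi_i$. The operator $v\partial_u-1$ multiplies $v^l$ by $-(l+1)$, so it is a bijection of $\mathcal A$. We may therefore choose $\psi_2,\dots,\psi_{k+1}$, one after another, so that all these coefficients vanish. By Taylor's formula for the logarithm,
\begin{equation}\label{eq:E}
\norm{E}_{C^j(Z\times[0,1])}\leq C_jm^{-k-1}\qquad\text{for every }j.
\end{equation}
This proves (1) for large $m$.

Over an open set on which $\log\det_\Theta g=(n+1)\phi$, we have $\varphi=\phi$ and $A=0$. By induction every $Q_i$ and every $\psi_i$ vanishes there. This proves (4).

\subsection{Estimates independent of the dimension}
The metric $G$ is invariant under $U(m)$. Given a point of $Y$ and $l$ tangent vectors at it, we can rotate so that they all belong to $Y\cap(Z\times\Cb^{m'})$, where $m'=\min\{m,l+1\}$. This submanifold is the fixed set of a group of isometries, so it is totally geodesic. Its metric has the potential $\phi-\log v+\psi$, with $s\in\Cb^{m'}$. Thus the value of $\nabla^jR(G)$ or $\nabla^jE$ on given vectors can be computed in a dimension which is bounded independently of $m$.

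In that dimension we apply Lemma~\ref{lem:chart}, using the uniform coordinates on $Z$ from its proof. We have $L-g=O(1/m)$ and $\psi=O(1/m^2)$, with all derivatives. So at the centre of the coordinates~\eqref{eq:chart}, the derivatives of $G$ of any given order are bounded independently of $m$ and of the point. They differ by $O(1/m)$ from the corresponding derivatives in the case $L=g$, $\psi=0$. Hence (3) follows from the last assertion of Lemma~\ref{lem:curv}.

Using~\eqref{eq:E} as well, we see that the values of $\nabla^jR(G)$ and $\nabla^jE$ on unit vectors are bounded by constants $C_j$ independent of $m$. So $G$ has bounded geometry and $E$ is bounded with all its derivatives. For $j\leq5$ these tensors have at most nine indices. The sum of their norms is therefore at most $C(2d)^{9/2}$, which gives (2) for large $d$. \qed

\section{Polynomial a priori estimates: Proof of Theorem~\ref{thm:perturb}}\label{sec:perturb}

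For $t\in[0,1]$ consider the equation
\begin{equation}\label{eq:MA}
\log\frac{\det(G+\ddb f)}{\det G}=(d+1)f-tE.
\end{equation}
We use the existence theorem of S.Y.~Cheng and S.T.~Yau~\cite[Theorem 4.4]{CY80}, which applies by~\cite[Theorem 9]{WY20}. It gives a unique solution $f=f_t$ which is bounded with all its covariant derivatives and for which $G_t=G+\ddb f_t$ is a K\"ahler metric bi-Lipschitz to $G$. The solution is obtained by the continuity method: $f_0=0$, and $t\mapsto f_t$ is continuous in the $C^4$ norm by the implicit function theorem. The Omori--Yau maximum principle gives $\abs{f_t}\leq\sup\abs{E}\leq d^{-k}$. The metric $G'=G_1$ is complete and satisfies $\Ric(G')=-(d+1)G'$.

In the rest of the proof, norms and covariant derivatives refer to $G$, and $\norm{f}_j=\sup\abs{\nabla^jf}$. The letter $C$ denotes absolute constants, which in particular do not depend on $k$ or $d$.

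\medskip
\noindent\textbf{Claim.} If $f=f_t$ satisfies $\norm{f}_j\leq1/2$ for all $j\leq4$, then $\norm{f}_j\leq d^{C-k/5}$ for all $j\leq4$.

\begin{proof}[Proof of Claim]
We first bound $\norm{f}_5$ by Bernstein's method. The hypothesis gives $\frac12G\leq G_t\leq2G$. The operator
\[
\Delta'=\tfrac12G_t^{i\bar j}(\nabla_i\nabla_{\bar j}+\nabla_{\bar j}\nabla_i)
\]
therefore satisfies
\[
\Delta'\abs{S}^2\geq\tfrac14\abs{\nabla S}^2-2\abs{S}\abs{\Delta'S}
\]
for every real tensor $S$.

Apply $\nabla^j$ to~\eqref{eq:MA} and commute derivatives. This expresses $\Delta'\nabla^jf$ as $(d+1)\nabla^jf-t\nabla^jE$, plus contractions of copies of $G_t^{-1}$ with tensors of the two forms
\begin{align*}
&\nabla^iR\otimes\nabla^{j-i}f&&(0\leq i<j),\\
&\nabla^{j_1+2}f\otimes\dots\otimes\nabla^{j_r+2}f&&(r\geq2,\ j_l\geq1,\ j_1+\dots+j_r=j).
\end{align*}
The number of terms depends only on $j$, and each contraction costs at most a fixed power of $d$. For $j\leq5$, each term contains at most one derivative of $f$ of order greater than four. Hence
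\begin{align*}
\abs{\Delta'\nabla^4f}&\leq d^C\big(1+\abs{\nabla^5f}\big),\\
\abs{\Delta'\nabla^5f}&\leq d^C\big(1+\abs{\nabla^5f}+\abs{\nabla^6f}\big).
\end{align*}
By Young's inequality,
\[
\Delta'\abs{\nabla^4f}^2\geq\tfrac18\abs{\nabla^5f}^2-d^C,\qquad\Delta'\abs{\nabla^5f}^2\geq-d^C\big(1+\abs{\nabla^5f}^2\big).
\]
So, for a suitable absolute constant $C'$, the function $Q=\abs{\nabla^5f}^2+d^{C'}\abs{\nabla^4f}^2$ satisfies $\Delta'Q\geq Q-d^C$. It is bounded. On functions, $\Delta'$ is the complex Laplacian of $G_t$, which is complete with bounded curvature. The Omori--Yau principle gives $Q\leq d^C$, and so $\norm{f}_5\leq d^C$.

Along a unit speed geodesic with tangent $V$, written in a parallel frame, Landau's inequality on the real line gives $\abs{\nabla_VS}^2\leq4\sup\abs{S}\sup\abs{\nabla^2S}$. Summing over an orthonormal basis, we get $\norm{f}_{j+1}^2\leq8d\norm{f}_j\norm{f}_{j+2}$. It follows that, for $j\leq4$,
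\[
\norm{f}_j\leq d^C\norm{f}_0^{1-j/5}\norm{f}_5^{j/5}\leq d^{C-k/5}.\qedhere
\]
\end{proof}

Choose $k$ and $d_1$ so that the bound in the Claim is at most $1/4$. The set of $t$ for which the hypothesis of the Claim holds is then open and closed, and it contains $0$. So the conclusion holds for $t=1$. Finally, by~\eqref{eq:curv},
\[
\abs{G'-G}+\abs{R(G')-R(G)}\leq d^C\max_{j\leq4}\norm{f_1}_j\leq d^{C-k/5}.
\]
After increasing $k$, this is at most $1/d$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $Z$, $\phi$ and $W$ be given by Theorem~\ref{thm:threefold}, and let $\Theta=\frac12dw\wedge dz\wedge ds$. Then $\det_\Theta g=\delta_3^{-4}=e^{4\phi}$ where $\abs{w}>W$. Apply Theorem~\ref{thm:approx}, with the constant $k$ of Theorem~\ref{thm:perturb}. For every large $d$ we obtain a domain $Y\subset\Cb^d$, a metric $G$ and a function $E$. By part (4) of that theorem, $(Y,G,E)$ coincides with $(\Uc_d,b,0)$ where $\abs{w}>W$.

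Both $Y$ and $\Uc_d$ are ball bundles over disc bundles over $\Uc_2$. Rescaling the fibres gives a diffeomorphism $Y\to\Uc_d$ which preserves $w$ and is the identity where $\abs{w}>W$. We use it to regard the complex structure of $Y$, the metric $G$ and the function $E$ as data on the smooth manifold $\Uc_d$. They are standard outside $\{\abs{w}\leq W\}$.

\subsection{Choosing the caps}
Let $\mathcal V$ be the manifold of unitary $2$-frames $(e,\nu)$ in $\Cb^d$. It is connected and real analytic. Fix a unit vector $e_0$. A polynomial in $e,\bar e,\nu,\bar\nu$ which vanishes on the open set
\[
\{(e,\nu)\in\mathcal V:2^{-l-1}<\abs{e-e_0}<2^{-l}\}
\]
vanishes on $\mathcal V$. So for each $l\geq1$ we can pick finitely many frames in this set, with distinct first vectors, such that a polynomial of degree at most $l$ which vanishes at all of them vanishes on $\mathcal V$. Enumerate all these frames as $(e_j,\nu_j)$, $j\geq1$. Then
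\begin{enumerate}
\item[(a)] the $e_j$ are distinct, differ from $e_0$, and converge to $e_0$;
\item[(b)] a polynomial which vanishes at every $(e_j,\nu_j)$ vanishes on $\mathcal V$.
\end{enumerate}

For each $j$, take unitary coordinates $\zeta=(\zeta_1,\zeta')$ in which $e_j$ and $\nu_j$ are the first and third basis vectors. For $r_j>0$ the map
\[
\mathcal C_j(\zeta)=\Big(\frac{1-\zeta_1}{r_j^2(1+\zeta_1)},\ \frac{\zeta'}{r_j(1+\zeta_1)}\Big)
\]
is a holomorphic isometry from $\Bb_d$, with the metric $\ddb(-\log(1-\abs{\zeta}^2))$, onto $(\Uc_d,b)$. It maps the segment $[0,e_j)$ into the positive real $w$-axis. Along this segment it maps $\nu_j$ to a non-zero multiple of $\partial/\partial s$, where $s$ is the third coordinate.

As $r_j\to0$, the cap $K_j=\mathcal C_j^{-1}(\{\abs{w}\leq2W\})$ shrinks to $e_j$. By (a), we can choose the $r_j$ so that the caps are pairwise disjoint and locally finite in $\Bb_d$, and so that $K_j$ misses $[0,e_i)$ whenever $i\neq j$.

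\subsection{The metric}
On each $K_j$, replace the complex structure and the metric of the ball by those of $Y$, pulled back by $\mathcal C_j$. Pull back $E$ in the same way, and extend it by zero. This defines a K\"ahler manifold $(M,G)$, diffeomorphic to the ball, and a smooth function $E$ on it.

By~\eqref{eq:logw}, the length of a curve which crosses a collar $\mathcal C_j^{-1}(\{W\leq\abs{w}\leq2W\})$ is bounded below, independently of $j$. So a curve of finite length eventually stays in one cap, or in the unmodified part of the ball. Since $Y$ and the ball are complete, $M$ is complete.

Every point of $M$ has a neighborhood on which $(G,E)$ agrees with the data of $Y$ or of the ball. So $G$ has bounded geometry, $E$ is bounded with all its derivatives, and (1)--(3) of Theorem~\ref{thm:approx} hold on $M$. By Theorem~\ref{thm:perturb} and~\eqref{eq:sec}, for large $d$ the manifold $M$ has a complete K\"ahler--Einstein metric with $-C\leq K\leq-1/2$, where $C$ is independent of $d$. After rescaling, this gives parts (1) and (2) of Theorem~\ref{thm:main}.

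\subsection{Bounded holomorphic functions}
Let $F$ be a bounded holomorphic function on $M$. The cap $K_j$ contains a copy of $Z\cap\{\abs{w}<2W\}$ as a complex submanifold. By Theorem~\ref{thm:threefold} and the identity theorem, $\partial F/\partial s$ vanishes on its zero section $\Uc_2\cap\{\abs{w}<2W\}$. In particular, it vanishes on the interval $W<w<2W$ of the real $w$-axis.

The function $t\mapsto dF_{te_j}(\nu_j)$ is real analytic along the unmodified part of $[0,e_j)$, and we have just seen that it vanishes on an interval there. So it vanishes near $t=0$. Let $F=\sum F_l$ be the expansion of $F$ at the origin in homogeneous polynomials. Then $(dF_l)_{e_j}(\nu_j)=0$ for all $j$ and $l$. By (b), $(dF_l)_\zeta(\nu)=0$ whenever $\zeta\neq0$ and $\ip{\nu,\zeta}=0$. Together with Euler's identity, this means that
\[
\partial F_l=l\,F_l\,\partial\log\abs{\zeta}^2\qquad\text{on }\Cb^d\setminus\{0\}.
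\]
Applying $\bar\partial$ gives $l\,F_l\,\ddb\log\abs{\zeta}^2=0$. Since $d\geq2$, we conclude that $F_l=0$ for all $l\geq1$. So $F$ is constant near the origin, and hence on $M$. \qed

\section{Proofs of Theorems~\ref{thm:domain} and~\ref{thm:retract}}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Let $\Omega$ be the domain $Y\subset\Cb^d$ of Section~\ref{sec:main}. It is diffeomorphic to $\Uc_d$. By Theorems~\ref{thm:approx} and~\ref{thm:perturb}, it has a complete K\"ahler--Einstein metric of pinched negative sectional curvature. By Theorem~\ref{thm:threefold}, the differential of every bounded holomorphic map on $\Omega$ annihilates $\partial/\partial s$ at $(1/4,0,\dots,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
Run the Ricci flow from $g$ for a short time. By results of W.X.~Shi~\cite{Shi89,Shi97}, the new metric is K\"ahler, has bounded geometry, and is bi-Lipschitz to $g$. By a result of V.~Kapovitch~\cite{Kap05}, the upper and lower bounds on the sectional curvature change by an amount which tends to zero with the time. So after this smoothing and a rescaling, we may assume that $g$ is admissible.

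Since $Z$ is Stein and contractible, $g$ has a global potential and $Z$ has a nowhere vanishing holomorphic form of top degree. For large $d$, Theorems~\ref{thm:approx} and~\ref{thm:perturb} give a ball bundle $Y\to Z$ with a complete K\"ahler--Einstein metric $G'$ of pinched negative sectional curvature. The manifold $Y$ is contractible, and the projection is a holomorphic retraction onto the zero section. By the uniqueness of complete K\"ahler--Einstein metrics, $U(m)$ acts by isometries of $G'$. So its fixed set, the zero section, is totally geodesic. The induced metric is bi-Lipschitz to $g$ by part (5) of Theorem~\ref{thm:approx}.
\end{proof}

\end{document}
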